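# A supersolid phase for bosons with nearest-neighbor interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A supersolid is a phase in which a Bose gas spontaneously breaks translation invariance while remaining condensed and superfluid. We prove that this happens in the thermodynamic limit for a finite-range Hamiltonian, the Bose–Hubbard model with nearest-neighbor repulsion. The result holds at large filling, throughout the region predicted by mean-field theory. It covers the ground state in dimension $d\ge2$ and positive temperatures in dimension $d\ge3$. We determine the one-body density matrix and the density correlations to leading order, uniformly in the distance and the volume. In particular, the momentum distribution has two macroscopic peaks, whose weights we compute.

## 1. Introduction

What becomes of a condensate when translation invariance is lost? Jauslin [Ja23] extended Lieb's Simplified approach [Li63] to systems without this symmetry, and used the extension to predict the momentum distribution. His computation rests on a factorization approximation, and the symmetry is broken by a one-body term in the Hamiltonian. Here we study an exact model in which the symmetry is broken spontaneously, and ask whether the same particles can form both a crystal and a condensate.

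This question goes back to Penrose and Onsager [PO56] and Gross [Gr57], and to the proposals of Chester [Ch70] and Leggett [Le70]. Lattice versions have been studied since [MT70]. The standard model is the Bose–Hubbard model with nearest-neighbor repulsion. Mean-field theory can be misleading for it: with hard-core bosons, simulations find that the checkerboard supersolid is preempted by phase separation [BS00]. With soft-core bosons they find a stable supersolid [SPe05].

Each of the two orders has been proved separately. Quantum Pirogov–Sinai theory [BKU96, DFF96] constructs lattice solids, but it treats the hopping as a perturbation and does not reach condensed phases. Reflection positivity gives condensation for hard-core bosons at half filling [KLS88], including in an imposed staggered potential [ALe04], but is not available for the present model. Condensation of dilute hard spheres in the thermodynamic limit was proved in the recent preprints [OA26a, OA26b]. For translation symmetry breaking in Gross–Pitaevskii theory, see [LN23]. To our knowledge, coexistence of the two spontaneous orders has not been proved for a translation invariant Bose gas with finite-range pair interactions.

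We prove this coexistence, together with a positive superfluid stiffness. There are two main steps.

The first is a Peierls argument that needs no information about the gapless degrees of freedom. We replace the field by complex numbers on a contour only, using the Berezin–Lieb inequalities as in [LSY05]. We then remove the phases by positivity and apply Dobrushin's shift [Do68]. The quantum system away from the contour is merely translated, so its free energy cancels exactly. Hölder's inequality in imaginary time is used in the spirit of [FL78].

The second step shows that the world-line measure is almost invariant under the addition of a random closed loop. Averaging over unpredictable paths before taking a second moment is an idea from [BPP98, HM98, PS14, GS22]. It was applied to the Bose gas, with detours around bad regions, in [OA26a], and we borrow that strategy. We implement it by translations on the lattice of integer currents, which also covers $d=2$ and the stiffness.

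The symmetry broken here is a lattice translation. We do not treat continuous translations, or small fillings.

Section 2 states the results and Section 3 sets up the world lines. Theorem 1 is proved in Section 4. Section 5 studies the addition of loops, from which Theorems 2 and 3 are deduced in Section 6.

## 2. The model and main results

Let $d\ge2$, $z:=2d$, and $\Lambda:=(\mathbb Z/L\mathbb Z)^d$ with $L\ge20$ even. On the bosonic Fock space over $\Lambda$, with $n_x:=a_x^*a_x$, consider
$$
H:=-t\sum_{\langle xy\rangle}(a_x^*a_y+a_y^*a_x)+\frac{\lambda U}2\sum_xn_x(n_x-1)+\lambda V\sum_{\langle xy\rangle}n_xn_y-\mu\sum_xn_x .
$$
Here $\langle xy\rangle$ runs over nearest-neighbor bonds, $t,U,V>0$, and $\mu>-zt$. The parameter $\lambda$ is small but independent of $L$, and the filling will be of order $1/\lambda$. We write $Z:=\operatorname{Tr}e^{-\beta H}$, and $\langle\cdot\rangle$ for the Gibbs state.

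### 2.1. The mean-field prediction

A coherent state with amplitudes $\varphi_x/\sqrt\lambda\ge0$ has energy $\lambda^{-1}\sum_{\langle xy\rangle}w(\varphi_x,\varphi_y)$, where
$$
w(a,b):=-2tab+Va^2b^2+\frac U{2z}(a^4+b^4)-\frac\mu z(a^2+b^2).
$$
Set $\mu_c:=2ztU/(zV-U)$ if $zV>U$, and $\mu_c:=\infty$ otherwise. We always assume $\mu\ne\mu_c$. Define $\alpha_1\ge\alpha_2>0$ by
$$
\alpha_1^2+\alpha_2^2=\frac\mu U,\quad 2\alpha_1\alpha_2=\frac{\mu_c}U\quad(\mu>\mu_c),\qquad\qquad
\alpha_1^2=\alpha_2^2=\frac{\mu+zt}{U+zV}\quad(\mu<\mu_c).
$$
Let $\phi^+_x$ equal $\alpha_1$ on even sites and $\alpha_2$ on odd sites, and let $\phi^-_x:=\phi^+_{x+e_1}$. Finally, let $W:=w-\min w$ on $[0,\infty)^2$, and $\mathcal Z:=\{(\alpha_1,\alpha_2),(\alpha_2,\alpha_1)\}$.

Constants $C,c>0$ depend only on $d,t,U,V,\mu$.

**Lemma 1.** *$W$ vanishes on $\mathcal Z$, and $W\ge c\operatorname{dist}(\cdot,\mathcal Z)^2$. For $(a_0,b_0)\in\mathcal Z$ and $a,b\ge0$,*
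$$
W(a,b)-W(a_0,b)\ge-C(b-b_0)^2. \tag{1}
$$

*Proof.* With $\Sigma:=a^2+b^2$, $\Pi:=ab$ and $\kappa:=V-U/z$, we have $w=\frac U{2z}\Sigma^2-\frac\mu z\Sigma+\kappa\Pi^2-2t\Pi$. If $\mu>\mu_c$, then
$$
W=\tfrac U{2z}(\Sigma-\mu/U)^2+\kappa(\Pi-\mu_c/2U)^2 .
$$
If $\mu<\mu_c$ and $\kappa>0$, then $t>\kappa\alpha_1^2$ and
$$
W=\tfrac U{2z}(\Sigma-2\alpha_1^2)^2+\kappa(\Pi-\alpha_1^2)^2+(t-\kappa\alpha_1^2)(a-b)^2 .
$$
If $\kappa\le0$, comparison with $\Pi=\Sigma/2$ gives $W\ge\frac{U+zV}{4z}(\Sigma-2\alpha_1^2)^2+t(a-b)^2$, with equality on $\mathcal Z$. In each case the zeros are nondegenerate and $W$ grows quartically, which proves the first claim.

For $|b-b_0|\le1$, (1) follows from $W(a_0,b)\le C(b-b_0)^2$. Otherwise, note that the $b^4$ terms cancel, so the left side is at least $-C(1+b^2)$. ∎

### 2.2. The supersolid phase

Fix $\beta_0,\epsilon>0$. There is a $\lambda_0>0$, depending only on $d,t,U,V,\mu,\beta_0,\epsilon$, such that the following theorems hold for all $\lambda\le\lambda_0$, all $L$, and all $\beta\ge\beta_0$. **If $d=2$, Theorems 2 and 3 also require $\beta\ge L$.** Letting $\beta\to\infty$ at fixed $L$ gives the ground state in every dimension $d\ge2$.

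**Theorem 1 (Crystalline order).** *For all $x,y\in\Lambda$,*
$$
\Big|\lambda^2\langle n_xn_y\rangle-\frac12\sum_{\sigma=\pm}(\phi^\sigma_x\phi^\sigma_y)^2\Big|\le\epsilon .
$$

**Theorem 2 (Off-diagonal order).** *For all $x,y\in\Lambda$,*
$$
\Big|\lambda\langle a_x^*a_y\rangle-\frac12\sum_{\sigma=\pm}\phi^\sigma_x\phi^\sigma_y\Big|\le\epsilon .
$$

To define the superfluid stiffness, multiply the hopping in the directions $\pm e_1$ by $e^{\pm i\Theta/L}$. With $Z(\Theta)$ the resulting partition function, set
$$
\Upsilon:=-\beta^{-1}L^{2-d}\,\partial_\Theta^2\log Z(\Theta)\big|_{\Theta=0}.
$$

**Theorem 3 (Superfluidity).** *We have $\Upsilon\ge1/\epsilon$.*

Let $N:=\sum_xn_x$ and $\boldsymbol\pi:=(\pi,\dots,\pi)$. The momentum distribution and the structure factor are
$$
\mathcal M(k):=\frac1{L^d\langle N\rangle}\sum_{x,y}e^{ik(x-y)}\langle a_x^*a_y\rangle,\qquad
\mathcal S(k):=\frac1{\langle N\rangle^2}\sum_{x,y}e^{ik(x-y)}\langle n_xn_y\rangle .
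$$
Summing Theorems 1 and 2 over $x$ and $y$ gives the following.

**Corollary (Supersolid).** *If $\mu>\mu_c$, then, up to errors $C\epsilon$ that are uniform in the volume,*
$$
\mathcal M(0)=\frac12\Big(1+\frac{\mu_c}\mu\Big),\qquad
\mathcal M(\boldsymbol\pi)=\frac12\Big(1-\frac{\mu_c}\mu\Big),\qquad
\mathcal S(\boldsymbol\pi)=1-\frac{\mu_c^2}{\mu^2}.
$$
*If $\mu<\mu_c$, these quantities equal $1,0,0$ up to $C\epsilon$.*

Thus, for any $\mu>\mu_c$ and any sufficiently small fixed $\lambda$, the gas has a Bragg peak, a condensate and a positive stiffness as $L\to\infty$. Below $\mu_c$, we only claim that the Bragg peak is small.

## 3. World lines

We choose a small number $\epsilon_1$, then a small $\tau_1\le\min(\beta_0,1)/8$, and finally $\lambda$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\lambda$ at fixed $\epsilon_1,\tau_1$, uniformly in $L$ and $\beta$. Pick $\tau\in[\tau_1,2\tau_1]$ such that $J:=\beta/\tau\ge4$ is an even integer.

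Lattice distances are $\ell^\infty$ distances. A set is *connected* if it is connected by steps of distance one, whereas *paths* take nearest-neighbor steps. At most $C^k$ connected sets of $k$ points contain a given point.

### 3.1. Integer currents

Let $\mathbb G:=\Lambda\times\mathbb Z/J\mathbb Z$. The vertex $(x,j)$ represents the site $x$ during the *window* $[j\tau,(j+1)\tau)$. For each $j$ and each ordered pair of neighbors $(x,y)$, draw an infinite list of independent uniform times in window $j$. Let $du$ be the joint law of all the lists.

A *configuration* $\omega$ is a family of integers $n_{x,j}$, $k_{xy,j}$ such that
$$
n_{x,j+1}-n_{x,j}=\sum_{y\sim x}(k_{yx,j}-k_{xy,j}).
$$
It defines occupation numbers $n_x(s)$ at all times: $n_x(j\tau)=n_{x,j}$, and a particle hops from $x$ to $y$ at the first $k_{xy,j}$ times of the corresponding list. Set $\mathsf p(\omega):=0$ if some $k_{xy,j}$ or some $n_x(s)$ is negative. Otherwise set
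$$
\mathsf p(\omega):=\frac1Z\prod_{x,j}f_{x,j}\prod_{\langle xy\rangle,j}f_{xy,j},\qquad f_{xy,j}:=e^{-\lambda V\int n_xn_y\,ds},
$$
$$
f_{x,j}:=e^{-\int(\frac{\lambda U}2n_x(n_x-1)-\mu n_x)\,ds}\prod_{y\sim x}\frac{(t\tau)^{k_{xy,j}}}{k_{xy,j}!}\prod_{\text{jumps of }n_x}\sqrt{\max(n_x(s^-),n_x(s^+))},
$$
where the integrals and the jumps are those in window $j$.

By the Dyson expansion in the hopping, $\mathbb P:=\mathsf p(\omega)\,du$ is a probability measure. The pair $(n(0),n(\beta/2))$ has law $\Psi^2$, where
$$
\Psi(n,n'):=Z^{-1/2}\langle n|e^{-\beta H/2}|n'\rangle\ge0 .
$$
The same expansion gives $Z(\Theta)=Z\,\mathbb Ee^{i\Theta\mathcal W}$, where $\mathcal W:=L^{-1}\sum_{x,j}(k_{x,x+e_1,j}-k_{x+e_1,x,j})$ is the winding number. Therefore
$$
\Upsilon=\frac{\mathbb E\mathcal W^2}{\beta L^{d-2}}. \tag{2}
$$

### 3.2. An a priori bound

Let $F$ be a nonnegative functional of the world lines in one window, for instance an event. Insert $F$ into the Dyson expansion of $e^{-\tau H}$, call the resulting kernel $\mathcal K_F$, and set
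$$
\|F\|:=Z^{-1/J}\|\mathcal K_F\|_J ,
$$
with the Schatten norm on the right. This quantity is subadditive, and $\|1\|=1$. It is also monotone in $F$, because $J$ is even and the kernels are nonnegative. If $F_j$ refers to window $j$, Hölder's inequality gives
$$
\mathbb E\prod_jF_j\le\prod_j\|F_j\|. \tag{3}
$$
For a function $G$ of the occupation numbers,
$$
\big\|e^{\int G(n(s))ds}\big\|^J=Z^{-1}\operatorname{Tr}e^{-\beta(H-G)}. \tag{4}
$$

For $S\subset\Lambda$, let $X_S$ be $\int\sum_{x\in S}n_x\,ds$ plus the number of hops on bonds that touch $S$, both taken in a given window.

**Lemma 2.** *For small $\lambda$, $\|e^{X_S}\|\le e^{C\tau|S|/\lambda}$.*

*Proof.* The operator $a_x^*a_y+a_y^*a_x$ couples the occupations $(i+1,l)$ and $(i,l+1)$, with matrix element $\sqrt{(i+1)(l+1)}$. At one of these two states, $(i+1)(l+1)\le2n_xn_y+1$. Each state is coupled to at most two others. By the Cauchy–Schwarz inequality, for any $\delta>0$,
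$$
a_x^*a_y+a_y^*a_x\le2\delta(2n_xn_y+1)+2/\delta .
$$
The kernel of $e^{X_S}$ is $e^{-\tau H'}$, where $H'$ is obtained from $H-\sum_{x\in S}n_x$ by multiplying the hopping on bonds that touch $S$ by $e$. Taking $\delta=\lambda V/(4et)$ and using the on-site repulsion, we get
$$
H'\ge H_{\rm out}+\sum_{x\in S}(n_x-C/\lambda),
$$
where $H_{\rm out}$ is the Hamiltonian on $\Lambda\setminus S$. Now $\operatorname{Tr}e^{-\beta H_{\rm out}}\le Z$, since it is the weight of the world lines that avoid $S$. Also $\sum_{n\ge0}e^{-\beta n}\le e^{1/\beta}\le e^{\beta/\lambda}$. Hence $\operatorname{Tr}e^{-\beta H'}\le Ze^{C\beta|S|/\lambda}$. ∎

We may therefore fix a constant $K$, independent of $\tau$, such that
$$
\big\|\{X_S\ge K\tau|S|/2\lambda\}\big\|\le e^{-\tau|S|/\lambda}. \tag{5}
$$
Moreover $\tau n_x(0)\le X_{\{x\}}$, so Jensen's inequality gives, for $\lambda\le\tau$,
$$
\langle e^{\lambda n_x}\rangle\le C. \tag{6}
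$$

## 4. Crystalline order, proof of Theorem 1

### 4.1. Contours

Let $\varphi_x:=\sqrt{\lambda n_x}$, evaluated at the start of a given window. Write $W_e:=W(\varphi_x,\varphi_y)$ for $e=\langle xy\rangle$. Take $\epsilon_1<\alpha_2/4$, and also $\epsilon_1<(\alpha_1-\alpha_2)/4$ if $\alpha_1>\alpha_2$. Choose $\theta\in(0,1)$ such that $W<\theta$ implies $\operatorname{dist}(\cdot,\mathcal Z)<\epsilon_1$.

A site is *correct* if $W_e<\theta$ for all of its bonds. A correct site $x$ has a sign $\sigma_x$ such that $|\varphi_y-\phi_y^{\sigma_x}|<\epsilon_1$ for $y=x$ and for each neighbor $y$. We set $\sigma_x:=+$ if $x$ is incorrect or if $\alpha_1=\alpha_2$. A *wall* is a bond across which $\sigma$ changes. Every wall has an incorrect endpoint.

Let $R$ be a large even constant, fixed below. The *contours* are the connected components of the $R$-neighborhood of the incorrect sites. A contour is *small* if it has fewer than $L/2$ sites, and *large* otherwise. A family of contours is *admissible* if it contains either all the large contours or none of them.

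The walls of an admissible family are exactly the bonds across which some function $\chi:\Lambda\to\{\pm\}$ changes sign. To see this, note that each plaquette contains an even number of walls, all from the same contour. A small contour lies in a box whose complement is connected and contains a winding line in each direction. Its walls therefore meet every closed path an even number of times. They define a function $\chi$, which is constant outside that box. The set of all walls comes from $\chi=\sigma$. Dividing by the functions of the small contours yields one for the union of the large contours.

**Lemma 3.** *If $\tau_1$ is small enough, there is a $q=o(1)$ with the following property. For every nonempty $Y\subset\Lambda$, the event that $Y$ is the union of an admissible family of contours has norm at most $q^{|Y|}$.*

*Proof.* **1. Choosing where to cut.** Let $I$ be the set of incorrect sites in $Y$, and $I_r$ its $r$-neighborhood, so that $Y=I_R$. For $r\le R-2$, put $A:=I_r$, $\partial A:=I_{r+1}\setminus I_r$ and $S:=I_{r+1}$. Define
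$$
g(\varphi):=\sum_{e\subset A}\min(W_e,\theta)-C_0\sum_{y\in\partial A}(\varphi_y-\phi_y^{\sigma_y})^2,
$$
where $C_0$ is $z$ times the constant in (1). Let $E_r$ denote the first sum.

The sites of $\partial A$ are correct. By Lemma 1, $g\ge E_r-C_1(E_{r+2}-E_r)$ for some constant $C_1$. Furthermore,
$$
E_2\ge\theta|I|/2,\qquad E_R\le d\theta(2R+1)^d|I| .
$$
If $C_1(E_{r+2}-E_r)>E_r/2$ held for all even $r\in[2,R-2]$, then $E_r$ would grow exponentially in $r$. We fix $R$ so large that this contradicts the two bounds above. Some $r\in[2,R-2]$ then satisfies
$$
g(\varphi)\ge E_r/2\ge c_1|Y|,\qquad c_1:=\tfrac14\theta(2R+1)^{-d}. \tag{7}
$$
There are at most $R\,3^{|Y|}$ choices of $(I,\sigma|_Y,r)$. Fix one, together with its function $\chi$. From now on $g$ is a fixed function on $[0,\infty)^S$.

**2. The shift.** Let $D_\pm:=\{x\notin A:\chi_x=\pm\}$. Every path from $D_+$ to $D_-$ meets $I$, so these sets are at distance greater than $r\ge2$. Let $\mathcal T$ be the identity on $D_+$ and the translation by $e_1$ on $D_-$. It is an isomorphism from the graph on $\Lambda\setminus A$ onto the graph on its image.

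Let $A'$ be the complement of that image, and $S':=A'\cup\mathcal T(\partial A)$. Then $A'\subset I_{r+1}$. Each $y\in\partial A$ has as many neighbors in $A$ as $\mathcal Ty$ has in $A'$, and no other site of the image has a neighbor in $A'$. The numbers of bonds touching $A$ and $A'$ are equal.

Given any $\varphi\in[0,\infty)^S$, define $\varphi'$ on $S'$ by
$$
\varphi'_{\mathcal Ty}:=\varphi_y\quad(y\in\partial A),\qquad \varphi'_x:=\phi_x^{\sigma_x\chi_x}\quad(x\in A').
$$
The sign $\sigma\chi$ does not change across bonds in $Y$, and $\phi^{\sigma_y\chi_y}_{\mathcal Ty}=\phi_y^{\sigma_y}$. Hence $W_e(\varphi')=0$ inside $A'$. On a bond from $A'$ to $\mathcal Ty$, it equals $W(a_0,\varphi_y)$ with $(a_0,\phi_y^{\sigma_y})\in\mathcal Z$. Pairing these bonds with those from $A$ to $y$ and using (1), we obtain
$$
\Delta(\varphi):=\sum_{e\text{ touching }A}W_e(\varphi)-\sum_{e\text{ touching }A'}W_e(\varphi')\ge g(\varphi). \tag{8}
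$$

**3. A trace inequality.** For $\zeta\in\mathbb C^S$, let $|\zeta\rangle$ be the coherent state on $S$. Let $H_S(\zeta):=\langle\zeta|H|\zeta\rangle$, an operator on the remaining sites, and $d\zeta:=\prod_xd^2\zeta_x/\pi$. We use the following two Berezin–Lieb inequalities, both consequences of Jensen's inequality (see [LSY05]):

- $\operatorname{Tr}e^{-\beta H_S(\zeta)}\le Z$ for every $S$ and $\zeta$.
- If $\tilde H=\int d\zeta\,|\zeta\rangle\langle\zeta|\otimes h(\zeta)$, then $\operatorname{Tr}e^{-\beta\tilde H}\le\int d\zeta\operatorname{Tr}e^{-\beta h(\zeta)}$.

Bounding each term of the Dyson expansion by its modulus also gives $\operatorname{Tr}e^{-\beta H_S(\zeta)}\le\operatorname{Tr}e^{-\beta H_S(|\zeta|)}$, where $|\zeta|:=(|\zeta_x|)_{x\in S}$.

Share the on-site terms of $H$ equally among the bonds. Then $\mathcal T$ matches all the terms that do not touch $A$ with those that do not touch $A'$. Consequently, $H_{S'}(\varphi'/\sqrt\lambda)$ is unitarily equivalent to $H_S(\varphi/\sqrt\lambda)-\Delta(\varphi)/\lambda$. Take
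$$
h(\zeta):=H_S(\zeta)-\lambda^{-1}g(\sqrt\lambda|\zeta|)+\lambda\sum_{x\in S}|\zeta_x|^2 .
$$
By (8) and the inequalities above,
$$
\operatorname{Tr}e^{-\beta\tilde H}\le Z\int d\zeta\,e^{-\beta\lambda\sum_x|\zeta_x|^2}=(\beta\lambda)^{-|S|}Z. \tag{9}
$$

Integration against $|\zeta\rangle\langle\zeta|\,d\zeta$ sends $\zeta_x$ to $a_x$ and $\bar\zeta_x$ to $a_x^*$. It sends a function of the $|\zeta_x|^2$ to its expectation at independent Gamma variables $\xi_x$ of shape $n_x+1$. In particular, $|\zeta_x|^2\mapsto n_x+1$ and $|\zeta_x|^4\mapsto(n_x+1)(n_x+2)$. Thus $\tilde H=H-G(n)$ for a function $G$ satisfying
$$
G(n)\ge\lambda^{-1}\mathrm E_\xi\,g(\sqrt{\lambda\xi})-C|Y|-C\lambda\sum_{x\in Y}n_x. \tag{10}
$$

**4. The contour persists through the window.** Suppose that the chosen data occur at the start of the window, and that $X_Y<K\tau|Y|/\lambda$. Throughout the window, $\sum_Y\lambda n_x(s)\le C|Y|$, and $\lambda n(s)$ stays within $\ell^1(Y)$-distance $2K\tau|Y|$ of its initial value.

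We have $\mathrm E_\xi(\sqrt{\xi_x}-\sqrt{n_x})^2\le3$. With $\xi$ taken at $n(s)$, it follows that
$$
\sum_{x\in S}\mathrm E_\xi(\sqrt{\lambda\xi_x}-\varphi_x)^2\le C(\tau+\lambda)|Y| .
$$
The function $\min(W,\theta)$ is Lipschitz, and $|\varphi_y-\phi_y^{\sigma_y}|<\epsilon_1$ on $\partial A$. So (7) and (10) imply
$$
\lambda G(n(s))\ge(c_1-C\sqrt{\tau+\lambda})|Y|\ge c_1|Y|/2
$$
if $\tau_1$ and $\lambda$ are small. By (4), (5) and (9), the event in the lemma has norm at most
$$
R\,3^{|Y|}\big(e^{-\tau|Y|/\lambda}+\lambda^{-|Y|}e^{-c_1\tau|Y|/2\lambda}\big).\qquad∎
$$

### 4.2. Consequences of the contour bound

**1.** Suppose that all sites of a nonempty set $S$ are incorrect. The contours that meet $S$, together with all the large contours, form an admissible family whose union contains $S$. Summing over its components, we find
$$
\|\{\text{all sites of }S\text{ are incorrect}\}\|\le q^{|S|/2}\exp\Big(|S|\sum_{k\ge1}(C\sqrt q)^k+L^d\sum_{k\ge L/2}(C\sqrt q)^k\Big)\le o(1)^{|S|}. \tag{11}
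$$

**2.** In the same way, the probability that a large contour exists is $o(1)$. So is the probability that some small contour $\Gamma$ comes within distance $|\Gamma|$ of $x$ or $y$. Outside these events, $x$ and $y$ are correct, and they lie outside the bounding box of every contour. Therefore $\sigma_x=\sigma_y$.

If $\alpha_1>\alpha_2$, translation by $e_1$ exchanges the two signs, so each has probability $\frac12+o(1)$. Together with (6), this gives
$$
\mathbb E(\varphi_x\varphi_y)^l=\frac12\sum_\sigma(\phi_x^\sigma\phi_y^\sigma)^l+O(\epsilon_1)+o(1),\qquad l=1,2. \tag{12}
$$
The case $l=2$ is Theorem 1. ∎

## 5. Adding a loop

From now on we assume $\beta\ge L$ if $d=2$, so that $J\ge L$ in that case.

Let $\ell$ be a simple oriented cycle in $\mathbb G$, or a cycle $x\to y\to x$ within one window. Define the configuration $\omega+\ell$ by the following changes:

- A step $(x,j)\to(y,j)$ increases $k_{xy,j}$ by one.
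- A step $(x,j-1)\to(x,j)$ increases $n_{x,j}$ by one.
- A step $(x,j)\to(x,j-1)$ decreases $n_{x,j}$ by one.

This is a translation on the set of configurations. The *variables at* $(x,j)$ are $n_{x,j}$ and the $k_{xy,j},k_{yx,j}$ with $y\sim x$. They change only if $\ell$ visits $(x,j)$.

### 5.1. Regular vertices

Call $(x,j)$ *regular* if
$$
\alpha_2^2/4\le\lambda n_{x,j}\le4\alpha_1^2,\qquad \lambda^{-1/2}\le k_{xy,j},\,k_{yx,j}\le2K\tau/\lambda\quad\text{for all }y\sim x .
$$
Call it *bad* if it, or one of its spatial neighbors, is not regular. Call it *fragile* if it is irregular, or can be made so by changing each of its variables by at most one.

Suppose that the bounds on $n$ and the upper bounds on $k$ hold, up to a factor two, at the vertices of $\ell$ and at their spatial neighbors. For small $\tau$, these vertices have $n_x(s)=n_{x,j}(1+O(\tau))$ throughout the window. Adding $\ell$ changes $n_x(s)$ by at most two. It therefore changes each exponent in $\mathsf p$ by $O(\tau)$. It also changes each of the $O(\tau/\lambda)$ existing square roots by a factor $1+O(\lambda)$. We record the result.

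> **(A)** Adding $\ell$ multiplies each affected $f_{xy,j}$ by $1+O(\tau)$. It multiplies each affected $f_{x,j}$ by $1+O(\tau)$, by $\sqrt{n_{x,j}}$ for each new jump of $n_x$, and by $t\tau/(k_{xy,j}+1)$ for each new hop $x\to y$.

A random subset of $\mathbb G$ is *sparse* if it contains any given set $S$ with probability at most $p^{|S|}$, where $p=o(1)$. A union of two sparse sets is sparse, because one of them must contain half of $S$. A neighborhood of fixed radius of a sparse set is also sparse, as one sees by passing to a well separated subset of $S$.

**Lemma 4.** *The set of fragile vertices is sparse.*

*Proof.* Let $\mathcal B_0$ be the set of $(x,j)$ such that $x$ is incorrect at time $j\tau$, or $X_{\{x\}}\ge K\tau/\lambda$ in window $j$. It is sparse by (3), (5), (11) and the inequality $\sum_{x\in S}X_{\{x\}}\le2X_S$.

If $(x,j)$ is fragile and at distance more than two from $\mathcal B_0$, then $\min(k_{xy,j},k_{yx,j})<\lambda^{-1/2}+1$ for some neighbor $y$. By (A), adding the cycle $x\to y\to x$ multiplies $\mathsf p$ by at least $c\tau\lambda^{-1/2}$.

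Fix the direction $y-x$, and a set $S$ of vertices at mutual distances at least six. Adding all the corresponding cycles is an injective map. Hence the probability that every vertex of $S$ is of this kind is at most $(C\sqrt\lambda/\tau)^{|S|}$. ∎

### 5.2. Random loops

**1. Arcs.** Let $1\le T\le L$ be an integer. For $0\le h\le T$, set $\bar h:=\min(h,T-h)$ and
$$
F(h):=(0,\bar h)+\frac1{100}\sum_{l\ge0}\ \sum_{i\ge1:\,(i+1)2^l\le T}2^{3l/4}\,\eta_{l,i}\,\big(1-|2^{-l}h-i|\big)_+ ,
$$
where the $\eta_{l,i}$ are independent and uniform in $[-1,1]^2$. The random part vanishes at $0$ and $T$, and its Lipschitz constant is at most $\frac14$.

The *arc* is the path in $\mathbb Z^3$ through the points $(h,\lfloor F(h)\rfloor)$, $h=0,\dots,T$. Between two consecutive points, it takes one step $e_1$ and then a shortest path in the transverse plane. Its points with first coordinate $h$ are within distance three of $(h,F(h))$.

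**2. Base loops.** Given $o\in\mathbb G$, map $\mathbb Z^3$ into $\mathbb G$ by sending $0$ to $o$. The three axes go to $e_1,e_2,e_3$ if $d\ge3$, and to $e_1,e_2$ and time if $d=2$. We use two kinds of random base loops $\gamma$.

- *Exchange loops.* Here $T\le L/2$, $o=(x,0)$ and $y=x+Te_1$. The loop follows the arc from $(x,0)$ to $(y,0)$ and steps to $(y,-1)$. It returns along the mirror image of the arc under $j\mapsto-1-j$, and steps from $(x,-1)$ to $(x,0)$.
- *Winding loops.* Here $T=L$, and $o$ is uniform among the $L^{d-1}J$ vertices with first coordinate zero. The arc closes up by itself.

**3. Detours.** For each arc of $\gamma$, pull the bad set of $\omega$ back to $\mathbb Z^3$, and call its connected components *clusters*. We say that $\gamma$ *fails* if a point of an arc, with first coordinate $h$, lies in a cluster with at least $\bar h/100$ points. Otherwise $\gamma$ *succeeds*. By Lemma 4, for every $\gamma$,
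$$
\mathbb P(\gamma\text{ fails})\le C\sum_{h\ge0}(Cp)^{\max(1,h/100)}=o(1). \tag{13}
$$

We use Kesten's boundary lemma ([Ke86, Lemma 2.23]; see [Ti13]). Let $\mathcal C\subset\mathbb Z^3$ be finite and connected. Let $\partial\mathcal C$ be the set of points at distance one from $\mathcal C$ that are joined to infinity by a path avoiding $\mathcal C$. Then any two points of $\partial\mathcal C$ are joined by a path in $\partial\mathcal C$.

If $\gamma$ succeeds, the ends of each arc lie outside the bounding box of every cluster that the arc meets. Follow the arc until it first meets a cluster $\mathcal C$. The preceding point and the point after the last visit to $\mathcal C$ both belong to $\partial\mathcal C$, which has no bad points. Join them within $\partial\mathcal C$, continue in the same way, and erase loops at the end. All choices are made by a fixed rule that uses only the arc and the clusters it meets.

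A detour at first coordinate $h$ requires $\bar h>100$, and stays within distance $\bar h/100$ of the arc. The new arc therefore lies in
$$
[0,T]\times[-T/6-3,\,T/6+3]\times[0,\,2T/3+3],
$$
and its first coordinate vanishes only at its starting point. We thus obtain a simple cycle $\ell(\gamma,\omega)$ in $\mathbb G$, with two properties.

> **(B)** The cycle has no bad vertex. Each of its vertices lies on $\gamma$, or within distance one of a bad vertex that is connected to $\gamma$ through bad vertices.
>
> **(C)** Success, and the cycle itself, depend on $\omega$ only through the set of bad vertices connected to $\gamma$ through bad vertices.

For an exchange loop, adding $\ell$ changes $n(0)$ by $\mathbf 1_x-\mathbf 1_y$ and leaves $n(\beta/2)$ unchanged. For a winding loop, it increases $\mathcal W$ by one.

**4. Overlaps.** Define $Q(\gamma,\gamma'):=\sum_{v\in\gamma,\,v'\in\gamma'}e^{-\operatorname{dist}(v,v')}$. Let $\Xi:=1$ for exchange loops, and $\Xi:=1/(L^{d-2}J)$ for winding loops.

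**Lemma 5.** *Let $\gamma,\gamma'$ be independent loops of the same kind, with the same $x,y$ if they are exchange loops. For $0<\delta\le c$,*
$$
\mathrm E_{\gamma,\gamma'}\big(e^{\delta Q}-1\big)\le C\delta\,\Xi .
$$

*Proof.* Let $Y_h:=e^{-D_h/5}$, where $D_h$ is the distance on the torus between the points $o+(h,F(h))$ and $o'+(h,F'(h))$. Since $F'$ is $\frac54$-Lipschitz, $Q\le C\sum_hY_h$. Including the mirror images costs at most a factor four.

Condition on $\gamma'$, and take $0=h_0\le h_1<\dots<h_m\le T/2$. If $h_i-h_{i-1}\ge2$, choose $l$ with $2^{l+1}\le h_i-h_{i-1}<2^{l+2}$. One of the tent functions of level $l$ is at least $\frac12$ at $h_i$, and is supported in $(h_{i-1},T)$. Its coefficient $\eta$ does not enter $Y_{h_1},\dots,Y_{h_{i-1}}$. Averaging $Y_{h_i}$ over that coefficient gives at most $C(2^{3l/4})^{-2}$.

We integrate in this way for $i=m,m-1,\dots$. Each step gives a factor $C(1+h_i-h_{i-1})^{-3/2}$, which is summable in $h_i$. For winding loops, we instead average the last factor $Y_{h_1}$ over $o$, which gives $C/(L^{d-1}J)$. In both cases,
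$$
\sum_{h_1<\dots<h_m\le T/2}\mathrm E\,Y_{h_1}\cdots Y_{h_m}\le C^m\,\Xi .
$$
Expanding $\prod_h(1+C\delta Y_h)$ proves the bound for the sum over $h\le T/2$. The other half is treated in the same way, starting from $T$. The two are combined using $2(e^{a+b}-1)\le(e^{2a}-1)+(e^{2b}-1)$. ∎

### 5.3. The second moment

Let $\mathsf p_\gamma$ be the restriction of $\mathsf p$ to the configurations for which $\gamma$ succeeds. Let $\nu_\gamma$ be its image under $\omega\mapsto\omega+\ell(\gamma,\omega)$. By (A) and (B), $\nu_\gamma$ vanishes wherever $\mathsf p$ does. Define
$$
(f,f'):=\int du\sum_{\omega:\,\mathsf p(\omega)>0}\frac{f(\omega)f'(\omega)}{\mathsf p(\omega)} .
$$

**Lemma 6.** *For small $\tau$ and then small $\lambda$,*
$$
(\nu_\gamma-\mathsf p_\gamma,\ \nu_{\gamma'}-\mathsf p_{\gamma'})\le3\big(e^{C\tau Q(\gamma,\gamma')}-1\big).
$$

*Proof.* **1. Shared components.** For a configuration $\omega$, consider the connected components of the $3$-neighborhood of its fragile set. Call a component *shared* if it meets both $\gamma$ and $\gamma'$, and let $m(\omega)$ be the total size of the shared components.

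Suppose that a vertex is bad for $\omega$, or for $\omega$ plus a cycle. Its $2$-neighborhood then lies in one component. It follows that adding a cycle does not change the bad vertices in any component that the cycle avoids. By (B), a cycle built from $\gamma$ for such a configuration stays in $\gamma$ and the components that meet $\gamma$.

We sum over nonempty families of disjoint connected sets that meet both loops. By Lemma 4,
$$
\mathbb E[e^m;\,m>0]\le\exp\Big(\sum_{v\in\gamma,\,v'\in\gamma'}\ \sum_{k>\operatorname{dist}(v,v')}(Cp)^k\Big)-1\le e^{\tau Q}-1. \tag{14}
$$

**2. A change of variables.** By definition, $(\nu_\gamma,\nu_{\gamma'})$ is the $du$-integral of the sum of
$$
\frac{\mathsf p(\omega_1)\mathsf p(\omega_2)}{\mathsf p(\omega_1+\ell_1)}
$$
over successful pairs with $\omega_1+\ell_1=\omega_2+\ell_2$, where $\ell_1:=\ell(\gamma,\omega_1)$ and $\ell_2:=\ell(\gamma',\omega_2)$. Set
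$$
\omega:=\omega_1-\ell_2=\omega_2-\ell_1 .
$$
This configuration agrees with $\omega_1$ off $\ell_2$. On $\ell_2$, it is within one of $\omega_2$, which is regular there. Hence $\mathsf p(\omega)>0$, and the summand equals $\mathsf p(\omega)$ times
$$
\frac{\mathsf p(\omega+\ell_1)\,\mathsf p(\omega+\ell_2)}{\mathsf p(\omega)\,\mathsf p(\omega+\ell_1+\ell_2)}. \tag{15}
$$

Every local factor that is unaffected by one of the two cycles cancels in (15). For the other factors, apply (A) to the addition of $\ell_1$, first to $\omega$ and then to $\omega+\ell_2$. The explicit terms in (A) agree up to a factor $1+O(\sqrt\lambda)$, because the relevant variables differ by at most one and are at least $\lambda^{-1/2}-2$. Each remaining factor thus contributes at most $e^{C\tau}$.

Consider two vertices of $\ell_1$ and $\ell_2$ at distance at most one. Either they lie on $\gamma$ and $\gamma'$ respectively, or they lie in a shared component of $\omega$. Therefore (15) is at most $e^{C\tau(Q+m(\omega))}$.

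**3. Multiplicity.** Given $\omega$, the bad set of $\omega_1=\omega+\ell_2$ is known in every component that meets $\gamma$ and is not shared. By (C), there are at most $2^{m(\omega)}$ possibilities for $\ell_1$. Each determines $\omega_2$, and hence $\ell_2$. If $m(\omega)=0$, both loops must succeed for $\omega$ itself.

Let $B$ be the probability that $m=0$ and both loops succeed. For small $\tau$, we have shown that
$$
(\nu_\gamma,\nu_{\gamma'})\le e^{C\tau Q}\big(B+\mathbb E[e^m;\,m>0]\big).
$$

**4. The other terms.** Clearly $(\mathsf p_\gamma,\mathsf p_{\gamma'})\le B+\mathbb P(m>0)$. Next, $(\nu_\gamma,\mathsf p_{\gamma'})$ is the probability that $\gamma$ succeeds for $\omega$ and $\gamma'$ succeeds for $\omega+\ell(\gamma,\omega)$. If $m(\omega)=0$, adding this cycle does not affect the success of $\gamma'$. So $(\nu_\gamma,\mathsf p_{\gamma'})\ge B$, and likewise with the two loops exchanged. Adding the four terms and using (14) proves the lemma. ∎

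Let $\bar\nu$ and $\bar{\mathsf p}$ be the averages of $\nu_\gamma$ and $\mathsf p_\gamma$ over $\gamma$. Lemmas 5 and 6 give
$$
(\bar\nu-\bar{\mathsf p},\ \bar\nu-\bar{\mathsf p})\le C\tau\,\Xi. \tag{16}
$$

## 6. Condensation and superfluidity

### 6.1. The one-body density matrix, proof of Theorem 2

Take exchange loops. By (16) and the Cauchy–Schwarz inequality, $\|\bar\nu-\bar{\mathsf p}\|_1\le C\sqrt\tau$. By (13), $\|\bar{\mathsf p}-\mathsf p\|_1=o(1)$.

The law of $(n(0),n(\beta/2))$ under $\bar\nu$ is its law under $\bar{\mathsf p}$, with $n(0)$ shifted by $\mathbf 1_x-\mathbf 1_y$. Extending $\Psi$ by zero to negative occupations, we deduce that
$$
\sum_{n,n'}\big|\Psi(n+\mathbf 1_x-\mathbf 1_y,n')^2-\Psi(n,n')^2\big|\le C\sqrt\tau+o(1). \tag{17}
$$
We have proved this for $y=x+Te_1$ with $T\le L/2$. By the lattice symmetries and the triangle inequality over at most $d$ steps, it holds for all $x$ and $y$.

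For $x\ne y$,
$$
\langle a_x^*a_y\rangle=\sum_{n,n'}\sqrt{(n_x+1)n_y}\ \Psi(n,n')\,\Psi(n+\mathbf 1_x-\mathbf 1_y,n').
$$
Since $\Psi\ge0$, (17) also bounds the squared $\ell^2$ distance between $\Psi$ and its shift. The Cauchy–Schwarz inequality and (6) yield
$$
\big|\lambda\langle a_x^*a_y\rangle-\mathbb E\,\varphi_x\varphi_y\big|\le C\tau^{1/4}+o(1).
$$
For $x=y$ the left side vanishes. We conclude using (12) with $l=1$, choosing $\epsilon_1$, $\tau_1$ and $\lambda$ small in this order. ∎

### 6.2. The stiffness, proof of Theorem 3

Take winding loops. By Lemma 2, $\mathbb E\mathcal W^2$ is finite. Adding a cycle increases $\mathcal W$ by one, so (13) gives
$$
\int du\sum_\omega\mathcal W\,(\bar\nu-\bar{\mathsf p})=\int du\sum_\omega\bar{\mathsf p}\ge\frac12 .
$$
By the Cauchy–Schwarz inequality and (16),
$$
\frac14\le\mathbb E\mathcal W^2\,\frac{C\tau}{L^{d-2}J}.
$$
Since $J=\beta/\tau$, (2) implies $\Upsilon\ge c\tau^{-2}$. This exceeds $1/\epsilon$ if $\tau_1$ is small. ∎
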